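\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tin}{\tau_{\mathrm{in}}}

\begin{document}

\title[Blow-up Rates and Generic Singularities]{Blow-up Rates and Generic Singularities of Three-Dimensional Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a Ricci flow on a closed oriented three-manifold becomes singular at a finite time $T$, then $(T-t)^{2-2/m}\max R$ has a finite positive limit for some integer $m\ge2$. Thus the rates of the rotationally symmetric examples of Angenent, Isenberg and Knopf are the only possible Type II rates. Our second main theorem states that the initial metrics leading to a Type II singularity form a meagre set, so that Type I singularities are generic. As an application, we identify the Gromov-Hausdorff and intrinsic flat limits at time $T$ in terms of the metric completion of the regular set.
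\end{abstract}

\maketitle

\section{Introduction}

This paper concerns metrics that converge smoothly away from a singular set while their curvature blows up on it. Lakzian \cite{L1}, following Lakzian-Sormani \cite{LS}, asked when the Gromov-Hausdorff (GH) and Sormani-Wenger intrinsic flat (SWIF) limits \cite{SW} of such a family are given by the completion of its smooth limit. The criteria in \cite{L1} assume controls on diameter, volume and Ricci curvature or contractibility. One of the families mentioned there is a Ricci flow approaching a singular time. For such a flow the controls cannot be assumed, and one needs to know how the singularity forms.

\begin{defn}
Let $g(t)$, $t\in[0,T)$, be a maximal Ricci flow with $T<\infty$ on a closed connected oriented three-manifold $M$, and let $R$ be its scalar curvature. The \emph{singular set} $S$ consists of the points $z$ at which $R(z,t)$ is unbounded. The singularity is of \emph{Type I} if $(T-t)\max_MR$ is bounded, and of \emph{Type II} otherwise.
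\end{defn}

By Perelman \cite{P1,P2}, $S$ is closed and $g(t)$ converges smoothly on $M\setminus S$ to a metric $g_T$. Perelman and Brendle \cite{Br} determined the noncompact blow-up limits. These limits do not reveal how fast the curvature grows, or which singularities are typical.

Hamilton \cite[Section 3]{H2} described Type II singularities heuristically, as the borderline between neckpinching and round extinction, and it has since been expected that generic singularities are of Type I. Angenent-Knopf \cite{AK} found the asymptotics of rotationally symmetric neckpinches. Gu-Zhu \cite{GZ} proved that Type II singularities exist. Angenent-Isenberg-Knopf \cite{AIK} constructed rotationally symmetric flows with blow-up rate $(T-t)^{-2+2/m}$ for every integer $m\ge3$. On the metric side, Lakzian \cite{L2} and Lakzian-Munn \cite{LM} studied symmetric neckpinches, Fang-Li \cite{FL} proved that the diameter stays bounded in dimension three, and Li \cite{Li} proved GH convergence. To our knowledge, no polynomial upper bound for the curvature was known in general. We determine all possible rates.

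\begin{thm}\label{rate}
For every such flow there is an integer $m\ge2$ for which
\[
\lim_{t\to T}\,(T-t)^{2-\frac2m}\max_MR(\cdot,t)
\]
exists and lies in $(0,\infty)$. If $m=2$, the limit is $1$ or $3/2$. In particular $(T-t)^2\max_M|\Rm|\to0$.
\end{thm}

See Section~\ref{examples} for the sharpness of this statement and the necessity of compactness. The polynomial bound is the global estimate that we need for our second theorem.

\begin{thm}\label{generic}
Let $M$ be a closed connected oriented three-manifold. For all initial metrics outside a meagre set in the $C^\infty$ topology, the Ricci flow either exists for all time or has a Type I singularity. More precisely, in the second case either $M$ shrinks to a round point, or all its pinch points are nondegenerate in the sense of Proposition~\ref{dichotomy}.
\end{thm}

Theorem~\ref{generic} concerns the first singular time only. For mean curvature flow, corresponding results are due to Sz\'ekelyhidi \cite{Sz} and Daniels-Holgate-Hershkovits-Sz\'ekelyhidi \cite{DHS}, after work of Sun-Xue \cite{SX}. Our estimates also answer the question of \cite{L1} for these flows.

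\begin{thm}\label{limit}
If $S\ne M$, then $S$ has finitely many components. Let $X$ be obtained from $M$ by collapsing each of them to a point, with the length metric induced by $g_T$. As $t\to T$, $(M,g(t))$ converges to $X$ in the GH sense, and in the SWIF sense to the integral current space defined in $X$ by integration over $M\setminus S$.
\end{thm}

Thus $X$ is the metric completion of $(M\setminus S,g_T)$, with the added points identified when they lie over the same component of $S$.

The main difficulty in Theorem~\ref{rate} is the following. Along a neck with axial coordinate $x$, the sphere over $x$ is on course to disappear at a time $T+P(x)$. If $P(x)\sim\alpha x^m$ takes negative values, then a cap travels down the neck with speed $1/|P'|$, and the curvature at its tip is $|P'|^{-2}$. This gives the rate. We must therefore rule out that $P$ vanishes to infinite order without vanishing identically. Eigenfunction expansions are ill suited to this, since modes without rotational symmetry dominate when $m$ is large. Instead we continue the flow to complex $x$ and apply Hadamard's three circles theorem to $P$.

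\begin{rmrk}
Several ideas are borrowed. The mode analysis of Section~\ref{modes} goes back to Herrero-Vel\'azquez \cite{HV} and Merle-Zaag \cite{MZ}, and the use of a window that grows as the perturbation decays is close to the PDE-ODI principle of Bamler-Lai \cite{BL}. Lemma~\ref{backward} is a form of the neck stability of Kleiner-Lott \cite{KL}. Lemma~\ref{trick} uses Angenent's parameter trick \cite{An}. As in \cite{Sz}, degenerate singularities are removed by exciting the linear mode. As in Bamler-Kleiner \cite{BK}, nearby flows are compared through the Anderson-Chow estimate \cite{AC}.
\end{rmrk}

Section~\ref{background} contains background and two parabolic lemmas. Sections~\ref{modes} and~\ref{holo} assign an order to each pinch point. We prove Theorem~\ref{rate} in Section~\ref{rates} and Theorem~\ref{generic} in Section~\ref{gen}. Section~\ref{examples} lists examples, and Section~\ref{app} proves Theorem~\ref{limit}.

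\section{Background}\label{background}

From now on we translate time so that the singular time is $0$.

\subsection{Regions of High Curvature}
Where $R>0$, let $\lambda$ be the least eigenvalue of $\Ric$ divided by $R$. Let $\iota(x,\omega)=(-x,-\omega)$ on $\R\times S^2$.

\begin{thm}[\cite{H2,P1,P2,Br}]\label{canon}
If $R(z_i,t_i)\to\infty$, then the flows rescaled at $(z_i,t_i)$ subconverge smoothly to the shrinking round cylinder, its quotient by $\iota$, the Bryant soliton, or a compact flow of positive curvature. Where $R$ is large, $|\partial_tR^{-1}|\le C$. Moreover $|\Rm|\le C(|R|+1)$, and $\Ric\ge-\gamma R-C_\gamma$ for each $\gamma>0$. All this holds uniformly for flows with given bounds on $T$ and on the initial curvature and injectivity radius.
\end{thm}

By the bound on $\partial_tR^{-1}$, the convergence persists forward in time as long as the flows exist and the limit has bounded curvature. If a compact limit occurs for a fixed flow, then $M$ shrinks to a round point and $|t|\max R\to3/2$ by \cite{H1}. \emph{We exclude this case from now on.}

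On the Bryant soliton $\lambda>0$, and every point moves toward the tip, where $\lambda=1/3$ and $R$ is maximal. At spatial infinity
\begin{equation}\label{bryant}
\lambda\to0\qquad\text{and}\qquad|\nabla R^{-1}|^{-2}\to R_{\rm tip}.
\end{equation}
Indeed, the potential $f$ satisfies $R+|\nabla f|^2=R_{\rm tip}$ and $|\nabla f||\nabla R^{-1}|=|\partial_tR^{-1}|\to1$.

Call $(z,t)$ \emph{$\delta$-cylindrical} if $t\ge-\delta$, $R\ge1/\delta$ and $\lambda\le\delta$ there. As $\delta\to0$, the rescaled flows at such points approach the cylinder or its quotient, so $\partial_tR^{-1}\to-1$. Call $z$ a \emph{pinch point} if $R(z,t)\to\infty$ and $\lambda(z,t)\to0$ as $t\to0$. Then $|t|R(z,t)\to1$. Let $Z$ be the set of pinch points.

\begin{lem}\label{backward}
For each $\delta>0$ there is $\delta'>0$ such that, if $(z,t)$ is $\delta'$-cylindrical, then $(z,s)$ is $\delta$-cylindrical for $-\delta'\le s\le t$. If $(z_i,t_i)$ is $\delta_i$-cylindrical, $\delta_i\to0$ and $z_i\to z$, then $z\in Z$. The set $Z$ is compact and nonempty.
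\end{lem}

\begin{proof}
Assume $\delta<1/3$. If the first claim fails, there are $z_i$ and $s_i<t_i$ with $R(z_i,s_i)\to\infty$, $\lambda(z_i,s_i)=\delta$, $\lambda(z_i,\cdot)\le\delta$ on $[s_i,t_i]$, and $\lambda(z_i,t_i)\to0$. The limit at $(z_i,s_i)$ is the Bryant soliton. Its points move toward the tip, so $t_i-s_i$ is bounded after rescaling. Then $\lambda(z_i,t_i)$ is bounded away from zero, a contradiction. The second claim follows from the first by passing to the limit. It implies the third, by \eqref{bryant}.
\end{proof}

\subsection{Charts}
Let $\bar g(t)=dx^2+2|t|g_{S^2}$, $\tau=-\log|t|$ and $\eps=\eps(\tau)=e^{-\tau/2}$. Let $W(G,\bar g)$ be the DeTurck vector field $G^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij})$. A \emph{chart} is a family of immersions $\Phi_t$ of sets $I\times S^2$, $I\subset\R$, into $M$ with $\partial_t\Phi_t=d\Phi_t\,W(\Phi_t^*g,\bar g)$. Then $\Phi_t^*g(t)=\bar g+h$ solves the Ricci-DeTurck equation.

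We take components in $\bar g$-orthonormal frames. Thus $h$ is a function of $(x,\tau)$ with values in the sections of a fixed bundle over $(S^2,g_S)$, where $g_S=2g_{S^2}$. With $D=(\eps\partial_x,\nabla^{S^2})$, the equation reads
\begin{equation}\label{pde}
\partial_\tau h=\mathcal F(h):=(\eps\partial_x)^2h+Lh+Q(h),
\end{equation}
where $Q(h)=A(h)D^2h+B(h)(Dh,Dh)+B_0(h)(h,h)$, the coefficients are analytic in $h$ and independent of $(x,\tau)$, and $A(0)=0$. The operator $L$ is the rough Laplacian of $g_S$, plus $1$ on multiples of $g_S$, minus $1$ on trace-free tensors tangent to $S^2$. Its spectrum is therefore
\begin{equation}\label{spec}
1\ \text{ on }g_S,\qquad0\ \text{ on }dx^2\text{ and }\omega_ig_S\ (i=1,2,3),\qquad\le-\tfrac12\ \text{ otherwise.}
\end{equation}

We write $\|\cdot\|$ for the supremum of the parabolic $C^{2,1/2}$ norms over regions of unit size in $x/\eps$ and $\tau$. Errors in equations are measured in the corresponding $C^{0,1/2}$ norm. A fixed point of $M$, lifted to the chart, moves with velocity $-W$, so
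\begin{equation}\label{drift}
|dx/d\tau|\le C\eps\|h\|.
\end{equation}
Fix $\delta_1$ so small that $Q$ can be absorbed in the Schauder estimates when $\|h\|\le\delta_1$.

\begin{lem}\label{extend}
There are $\delta_0\ll\delta_1$ and $\ell_0$ with the following property. An immersion at a late time $\tin$ with $|h|_{C^4}\le\delta_0$ continues to a chart with $\|h\|\le\delta_1$ over slabs $I_i\times[\tin+i,\tin+i+1]$, where $I_0\supset I_1\supset\cdots$. Moreover $x\in I_i$ whenever, at time $\tin+i$, the chart is defined with $|h|\le\delta_0$ over $[x-\ell_0\eps,x+\ell_0\eps]$.
\end{lem}

\begin{proof}
Near such $x$, the tensor $h$ is small in $C^4$ at time $\tin+i$. For $i\ge1$ this follows from interior estimates and interpolation. By Theorem~\ref{canon}, the pullback of the flow by this fixed immersion stays $C^{3,1/2}$-close to $\bar g$ for one unit of $\tau$. Cut it off to $\bar g$ outside a $2\eps$-neighborhood of the set of such $x$. Solve the harmonic map heat flow from the resulting metrics to $\bar g$, starting at the identity. The solution consists of diffeomorphisms $C^4$-close to the identity. Composing the immersion with their inverses continues the chart.
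\end{proof}

All charts will be continued in this way. By using even cutoffs we preserve the symmetry $\Phi\circ\iota=\Phi$ when it is present. The same constructions apply to a background cylinder with any other extinction time, as long as the flow exists.

\subsection{Approximate Solutions}

\begin{lem}\label{compare}
Let a chart be defined over an interval $I$ at time $\tau$. Suppose that $u$ solves \eqref{pde} over $I\times[\tau,\tau']$ with error at most $\eta$, that $\|u\|\le\delta_0/2$, and that $\|u-h\|\le\eta$ at time $\tau$. If $\ell\ge\ell_0$ and $\eta':=Ce^{C(\tau'-\tau)}(\eta+e^{-\ell})\le\delta_0/2$, then at distance at least $C\ell\eps(\tau)$ from $\partial I$ the chart is defined until $\tau'$ and $\|h-u\|\le\eta'$.
\end{lem}

\begin{proof}
On each slab $h-u$ is bounded and solves a linear parabolic system with forcing at most $\eta$. Apply the Schauder estimate with weight $1/\cosh((x-x_0)/\eps)$ to a cutoff of $h-u$. It shows that an initial bound $d$ becomes $C(d+\eta+e^{-\ell})$ after the interval is shortened by $C\ell\eps$. Lemma~\ref{extend} supplies the next slab. The lengths lost form a geometric series.
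\end{proof}

For a small fixed $\theta>0$ consider the convex sets
\[
V_\rho=\bigcup_{-\rho<x<\rho}\{\zeta\in\mathbb C:|\zeta-x|<\theta(\rho-|x|)\}.
\]
For functions holomorphic in $x$ we take the supremum in $x$ of the norms in $(\omega,\tau)$. Derivatives in $x$ are then controlled by Cauchy's estimates.

\begin{lem}\label{trick}
Let $u$ be holomorphic on $V_\rho$ during $[\tau,\tau']$, with $\|u\|\le\delta_0$ and error at most $\eta$ in \eqref{pde}. Let $h$ be a solution over $(-\rho,\rho)$ with $\|h-u\|\le\eta$. Suppose that $\rho\gg\eps(\tau)$ and that $\eta'=Ce^{C(\tau'-\tau)}\eta$ is small.

(a) If $h=u$ at time $\tau$, then $h$ extends holomorphically to $V_{\rho-C\eps(\tau)}$, with $\|h-u\|\le\eta'$.

(b) In any case the same holds on the disc $|x|<\theta\eps(\tau)$ from time $\tau+1$ on.
\end{lem}

\begin{proof}
Let $b$ be a mollification at scale $\eps(\tau)$ of $(\rho-C\eps(\tau)-|x|)_+$. Let $d$ and $\hat u$ be cutoffs of $h-u$ and $u$, unchanged near $\operatorname{supp}b$. On the whole cylinder
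\[
\partial_\tau d=\mathcal F(\hat u+d)-\mathcal F(\hat u)+f,\qquad f=O(\eta),
\]
and near $\operatorname{supp}b$ the function $-f$ is the error of $u$.

For real $|\zeta|<\theta$, substitute $x+\zeta b(x)$ for $x$. This replaces $\partial_x$ by $(1+\zeta b')^{-1}\partial_x$. The coefficients and forcing of the new system are holomorphic in $\zeta$ for $|\zeta|<\theta$. For small $\theta$ it is a small perturbation of the linear system. The contraction principle, on successive unit intervals, gives a solution $d_\zeta$ with zero initial data. It is holomorphic in $\zeta$ and bounded by $\eta'$. By uniqueness $d_\zeta(x)=d(x+\zeta b(x))$ for real $\zeta$. So $d$ extends to each disc with center $x$ and radius $\theta b(x)$. These extensions agree because they agree on the real axis.

For (b), take a bump function $b$ of height $\eps(\tau)$ at $0$ and of comparable width. Multiply it by a function of time rising from $0$ to $1$ during $[\tau,\tau+1]$. This adds a term $O(\theta)\eps\partial_x$, and the initial data do not depend on $\zeta$.
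\end{proof}

\section{Mode Analysis $\Longrightarrow$ Two Kinds of Pinch Points}\label{modes}

\begin{defn}
Let $e>0$, $\mu=|a|+|b|$ and $E=\mu+e$. We call $(z,t)$ an \emph{$(a,b,e)$-neck of scale $r$} if there is an immersion $\Phi$ of $\{|y|\le E^{-1/20}\}\times S^2$ with $z\in\Phi(\{0\}\times S^2)$ and
\[
r^{-2}\Phi^*g(t)=dy^2+(1+ay+by^2)g_S+v,\qquad\sum_{i\le10}|\nabla^iv|\le e(1+|y|)^3.
\]
\end{defn}

On such a neck the curvature formulas for warped products give
\begin{equation}\label{curv}
r^{-2}R^{-1}=1+ay+by^2+4b,\qquad\lambda=-2b,
\end{equation}
up to errors $O((e+E^{3/2})(1+|y|)^3)$. The first formula holds in $C^2$.

\begin{lem}\label{step}
There is $C_0$ such that the following holds for every large $\Lambda$, when $E$ and $r$ are small depending on $\Lambda$. If $(z,t)$ is an $(a,b,e)$-neck of scale $r$ and $t'=t+(1-\Lambda^{-1})r^2<0$, then $(z,t')$ is an $(a',b',e')$-neck of scale $r'=\Lambda^{-1/2}r(1+O_\Lambda(E))$, with
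\begin{gather*}
|a'-\Lambda^{1/2}a|\le C_0\Lambda^{1/2}e,\qquad|b'-b|\le C_0e,\qquad e'=C_0\Lambda^{-1/2}e+E^{3/2}.
\end{gather*}
\end{lem}

\begin{proof}
Normalize $r=1$, put $\ell=E^{-1/20}$, and use the background cylinder with extinction time $t+1$. Let $u$ solve the linear part of \eqref{pde} with initial value $(ay+by^2)g_S+v$, where $v$ is cut off near $|y|=\ell$. Over $|y|\le\ell$ we have $\|u\|\le C_\Lambda E^{17/20}$. Lemma~\ref{compare} gives
\begin{equation}\label{during}
\|h-u\|\le C_\Lambda E^{17/10},\qquad\|h\|\le E^{3/4}\qquad\text{over }|y|\le\ell/2
\end{equation}
for $\log\Lambda+2$ units of $\tau$, or until the flow ends. After the first unit the same holds for higher derivatives.

We evaluate $u$ at $t'$ in the variable $y'=\Lambda^{1/2}y$. The polynomial part becomes $(\Lambda^{1/2}ay'+by'^2+O(\Lambda E))g_S$. Split $v$ according to \eqref{spec}. Its component along $g_S$ becomes $\Lambda f(\Lambda^{-1/2}y')g_S$, where $f$ results from the heat equation in time less than one. Hence $|f^{(i)}|\le Ce(1+|y|)^3$. The quadratic Taylor polynomial of $f$ at $0$ gives the corrections to $a'$ and $b'$, and the remainder is at most $C\Lambda^{-1/2}e(1+|y'|)^3$ with its derivatives. The components in $\ker L$ equal their values at $y'=0$ up to the same bound. The remaining components obey this bound by \eqref{spec}.

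Remove the constant multiples of $g_S$, $dy'^2$ and $\omega_ig_S$ by changing the scale, dilating $y'$, and applying a conformal map of $S^2$. Each change has size $O_\Lambda(E)$. Translate $y'$ by $O_\Lambda(E^{17/20})$, using \eqref{drift}, to center the neck at $z$. The resulting errors are at most $C_\Lambda E^{17/10}\ll E^{3/2}$. The new domain is long enough because $E'\ge c\Lambda^{-1/2}E$.
\end{proof}

Iterating gives necks $(a_j,b_j,e_j)$ of scales $r_j$ at times $t_j$, with
\begin{equation}\label{clock}
(t_{j+1}+r_{j+1}^2)-(t_j+r_j^2)=O_\Lambda(E_jr_j^2).
\end{equation}
After enlarging $C_0$, formula \eqref{curv} shows that at $\delta$-cylindrical points
\begin{equation}\label{mu}
\mu_j\le C_0(e_j+E_j^{3/2})+o(1)\qquad\text{as }\delta\to0.
\end{equation}
This controls the iteration. Given a small $\bar E$, let $z$ be $\delta$-cylindrical on $[t_0,t]$ with $\delta$ small. Then $(z,t_0)$ is a neck with $E\le\bar E^{3/2}$. Starting from any such neck, \eqref{mu} and induction give $e_j\le2\bar E^{3/2}$ and $E_j\le\bar E$ as long as $t_j\le t$. At a pinch point the iteration never stops, and $\limsup E_j\le C\limsup E_j^{3/2}$, so $E_j\to0$.

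Put $c_0=1/(100C_0)$. For large $\Lambda$ and small $\bar E$, Lemma~\ref{step} gives
\begin{equation}\label{cone}
\begin{aligned}
e>c_0\mu&\ \Longrightarrow\ e'\le2C_0\Lambda^{-1/2}e,\\
e\le c_0\mu&\ \Longrightarrow\ e'/\mu'\le e/(2\mu)+CE^{1/2}\le c_0.
\end{aligned}
\end{equation}
Call a neck \emph{sloped} if $|b|+e\le c_0|a|$.

\begin{lem}\label{sloped}
Start the iteration at a sloped neck. As long as $E_j\le\bar E$, the necks are sloped, $|a_{j+1}|\ge2|a_j|$, and
\[
t_j+r_j^2=t_0+r_0^2+O_\Lambda(|a_0|r_0^2).
\]
Moreover $|a_j|r_j$ and $|\nabla R^{-1}|(z,t_j)$ are both equal to
\[
|a_0|r_0\exp O_\Lambda\bigl(e_0/|a_0|+\bar E^{1/2}\bigr).
\]
\end{lem}

\begin{proof}
We have $|a'|\ge\Lambda^{1/2}|a|/2$ and $|b'|+e'\le|a|$, which proves the first two claims. So $\sum E_j^{1/2}\le C\bar E^{1/2}$, and \eqref{cone} gives $\sum e_j/|a_j|\le C(e_0/|a_0|+\bar E^{1/2})$. Now multiply the identities
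\[
a_{j+1}r_{j+1}=a_jr_j\bigl(1+O(e_j/|a_j|)+O_\Lambda(E_j)\bigr)
\]
and use \eqref{curv}. Finally $E_jr_j^2\le C|a_0|r_0r_j$, so we may sum \eqref{clock}.
\end{proof}

\begin{prop}\label{dichotomy}
A pinch point $z$ is of one of two kinds.

\emph{Nondegenerate:} for large $j$ we have $b_j>0$, $|a_j|+e_j=o(b_j)$ and $b_{j+1}/b_j\to1$.

\emph{Degenerate:} there is $\kappa>0$ such that, for each $|t|\le\kappa$, some immersion $\Phi$ of $\{|y|\le|t|^{-\kappa}\}\times S^2$ satisfies
\begin{equation}\label{deg}
\bigl||t|^{-1}\Phi^*g(t)-dy^2-g_S\bigr|_{C^{10}}\le|t|^\kappa,\qquad z\in\Phi(\{|y|\le1\}\times S^2).
\end{equation}
\end{prop}

\begin{proof}
If $e_j>c_0\mu_j$ for all $j$, then $E_j\le C2^{-j}$ by \eqref{cone}, and $|t_j|=r_j^2(1+O(2^{-j}))$ by \eqref{clock}. Then \eqref{during} gives \eqref{deg}.

Otherwise $e_j/\mu_j\to0$ by \eqref{cone}. If $a_j/\mu_j$ did not tend to zero, Lemma~\ref{step} would produce a sloped neck. This contradicts $E_j\to0$. Thus $|a_j|+e_j=o(|b_j|)$ and $b_{j+1}/b_j\to1$. By \eqref{curv} this is incompatible with \eqref{deg}.

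Suppose $b_j<0$ for large $j$. Let $m_1\le m_2\le m_3$ be the eigenvalues of the curvature operator. Hamilton's ODE $\dot m_1=m_1^2+m_2m_3$, with its cyclic permutations, gives
\[
\frac d{dt}\frac{m_1+m_2}{m_3}=\frac{m_1^2+m_2^2}{m_3}-\frac{(m_1+m_2)m_1m_2}{m_3^2}\ge\frac{(m_1+m_2)^2}{4m_3}
\]
on a neck. The least eigenvalue of $\Ric$ is simple there and is a concave function of $\Ric$. Hence
\[
(\partial_t-\Delta)\lambda\ge2\langle\nabla\log R,\nabla\lambda\rangle+cR\lambda^2.
\]
Choose a large $j_0$ with $b_*:=|b_{j_0}|=\max_{j\ge j_0}|b_j|$. Suppose that $\lambda\ge A_j-B_jy^{80}$ on the $j$-th neck, where $b_*/2\le A_j\le b_*$ and $B_j\ge b_*^3$. By \eqref{curv} this holds at $j_0$, with $A_{j_0}=b_*$ and $B_{j_0}=o(b_*)$.

With $s=(t-t_j)/r_j^2$, the function
\[
A_j+c'A_j^2s-B_je^{Cs}(1+y^2)^{40}
\]
is a subsolution in the chart \eqref{during}. Indeed, where the last term is below $A_j/2$ the reaction term absorbs $c'A_j^2$, and elsewhere a large $C$ does. At $|y|=E_j^{-1/20}/2$ the function is below $-1$. By the maximum principle and rescaling, we may take
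\[
A_{j+1}=\min(b_*,A_j+c'A_j^2/2-CB_j),\qquad B_{j+1}=\max(B_j/2,b_*^3).
\]
The total decrease of $A_j$ is $O(B_{j_0})=o(b_*)$, so the induction continues. Thus $\lambda(z,t_j)\ge b_*/2$ for all $j\ge j_0$, a contradiction.
\end{proof}

\section{Holomorphic Estimates $\Longrightarrow$ Finite Order or Collapse}\label{holo}

For $p$ and $n=(n_0,n')\in\mathbb C\times\mathbb C^3$ near zero, put
\[
\Sigma(p,n)=n_0\,dx^2+\Bigl((1+p)\frac{1-n'\cdot n'}{(1+n'\cdot\omega)^2}-1\Bigr)g_S.
\]
For real parameters $\bar g+\Sigma$ is a round cylinder with vanishing DeTurck field. Therefore
\begin{equation}\label{family}
\mathcal F(\Sigma(p,n))=p\,\partial_p\Sigma(p,n),
\end{equation}
and this persists for complex parameters. Let $\pi$ be the projection onto the first two eigenspaces in \eqref{spec}. Every small section over $S^2$ is uniquely $\Sigma(p,n)+w$ with $\pi w=0$, and $(p,n,w)$ depends holomorphically on it. We set
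\[
P=e^{-\tau}p.
\]

Fix $\delta_2\ll\delta_0$ and a small $\beta>0$. Put
\[
q=1+\beta/100,\qquad\eps_j(\tau)=e^{-(1/2-j\beta)\tau}.
\]
All times are large depending on $\beta$. A holomorphic family of sections, real for real $x$, is \emph{good} at time $\tau$ if
\[
\|w\|\le e^{-\beta\tau},\qquad|n|\le\delta_2-e^{-\beta\tau/2},\qquad|p|\le2\delta_2.
\]

\subsection{A Truncated Equation}
Suppose $h$ is good on $V_\rho$ at time $\tau$, where $\rho\ge\eps_6(\tau)$. Let $\varphi$ be the Riemann map from the unit disc onto $V_\rho$ with $\varphi(0)=0$ and $\varphi'(0)>0$. Since $V_\rho$ is convex, $|\varphi'|\ge\theta\rho/4$ and $\varphi$ is H\"older continuous up to the boundary. By the Schwarz lemma, $\varphi(\{|\zeta|<r\})$ lies between the discs of radii $\theta\rho r$ and $\rho r$.

Let $N=\lceil e^{\beta\tau}\rceil$, and let $\Pi_N$ truncate Taylor series in $\zeta$ at degree $N$. The \emph{model equation} is \eqref{pde} with $\partial_x$ replaced by
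\[
\mathfrak d=\varphi'(\zeta)^{-1}\partial_\zeta\Pi_N.
\]
On bounded holomorphic functions on $|\zeta|<r$, with values in any Banach space, $\|\mathfrak d\|\le CN^2/(\rho r)$. Hence
\begin{equation}\label{small}
\|\eps(s)\mathfrak d\|\le e^{-2\beta s}\qquad\text{for }s\ge\tau\text{ and }1/N\le r\le1.
\end{equation}
So the model equation needs no boundary condition. For small data it is solved on unit time intervals by the contraction principle, and solutions restrict to solutions on smaller discs. Let $u$ be the solution with initial value $h\circ\varphi$.

\begin{lem}\label{model}
Let $s_0\ge\tau$, $qs_0\le s_1\le(1+\beta/2)s_0$ and $r\ge1/N$. Suppose that, at time $s_0$, $u$ is good on $|\zeta|<r$ and $|P|\le\delta_2e^{-s_1}$. Then $u$ exists there until $s_1$, with $\|u\|\le C\delta_2$ and
\begin{equation}\label{change}
\|w(s)\|\le Ce^{-\beta s},\quad|n(s)-n(s_0)|\le Ce^{-\beta s_0},\quad|P(s)-P(s_0)|\le Ce^{-(1+\beta)s_0}.
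\end{equation}
At time $s_1$ it is good, with a margin of at least $e^{-\beta s_1}/2$ in each inequality.
\end{lem}

\begin{proof}
While $u$ is small, \eqref{small} shows that for each $\zeta$ it solves the $x$-independent form of \eqref{pde} with a forcing term $f=O(e^{-2\beta s})$. Apply $\pi$ and use \eqref{family} and $\pi Lw=0$. This gives
\[
(\dot p-p,\dot n)=O(\delta_2\|w\|+\|f\|),\qquad\dot w=Lw+O(\delta_2\|w\|+\|f\|).
\]
By \eqref{spec} and the Schauder estimates with an exponential weight in time,
\[
\|w(s)\|\le Ce^{-(s-s_0)/4}e^{-\beta s_0}+Ce^{-2\beta s}.
\]
Integrating $\dot n$ and $\dot P=e^{-s}(\dot p-p)$ gives \eqref{change}. In particular $|p|\le3\delta_2/2$ until $s_1$, so $u$ stays small. The margins follow from $s_1\ge qs_0$.
\end{proof}

\begin{lem}\label{shadow}
Suppose $u$ exists with $\|u\|\le C\delta_2$ on $|\zeta|<r$ until a time $\tau'\le\tau^2$, where $r\ge1/N$. Let $\rho'\ge\rho/N^2$ and $V_{\rho'}\subset\varphi(\{|\zeta|<(1-N^{-1/2})r\})$. Then until $\tau'$ the solution $h$ is defined and holomorphic on $V_{(1-1/N)\rho'}$, with $\|h-u\circ\varphi^{-1}\|\le\exp(-N^{1/4})$.
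\end{lem}

\begin{proof}
On the smaller disc, the Taylor tails of $u$ and $\mathfrak du$ gain a factor $(1-N^{-1/2})^N$. So $u\circ\varphi^{-1}$ solves \eqref{pde} with error at most $\exp(-N^{1/3})$. Apply Lemma~\ref{compare} with $\ell=N^{1/2}$, and then Lemma~\ref{trick}(a). The growth factor $e^{C\tau^2}$ is negligible, and the length lost is $CN^{1/2}\eps(\tau)\le\rho'/N$.
\end{proof}

Taking $r=1$ and $\rho'=\theta\rho/2$ gives the following, with $c_1=\theta^2/4$.

\begin{cor}\label{disc}
Let $q\tau\le\tau'\le(1+\beta/2)\tau$. Suppose that, at time $\tau$, $h$ is good on a disc with real center and radius $\rho\ge\eps_6(\tau)$, and that $|P|\le\delta_2e^{-\tau'}$ there. Then on the concentric disc of radius $c_1\rho$, $h$ is holomorphic until $\tau'$, satisfies \eqref{change} with $s_0=\tau$, and is good at time $\tau'$.
\end{cor}

On any fixed smaller fraction of this disc, Cauchy's estimates and \eqref{change} give
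\begin{equation}\label{Rp}
R^{-1}=|t|\bigl(1+p+O(|t|^\beta)\bigr),\qquad\lambda=O(|t|^\beta).
\end{equation}
Here the first formula concerns the holomorphic extension of $R^{-1}$ in $x$, and the second holds at real points.

\subsection{The Order of a Degenerate Point}

\begin{prop}\label{persist}
Let $z$ satisfy \eqref{deg}. Let $\beta$ be small and then $\tin$ large, depending on $\kappa$ and the bounds in Theorem~\ref{canon}. Start a chart at $\tin$ from an immersion satisfying \eqref{deg} up to factors of $2$. Then the position $x(\tau)$ of $z$ has a limit $x_\infty$, and there is $n_\infty$ with $|n_\infty|\le e^{-\beta\tin/2}$ such that
\begin{equation}\label{conv}
\|h-\Sigma(0,n_\infty)\|\le e^{-\beta\tau/4}\qquad\text{over }|x-x_\infty|\le\eps_6(\tau),\quad\tau\ge\tin.
\end{equation}
At the times $\tau_k=q^k\tin/(1-15\beta)$, $h$ is good on $|x-x_\infty|<\eps_7(\tau_k)$, with $|P|\le\delta_2e^{-\tau_{k+1}}$.
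\end{prop}

\begin{proof}
For $\tau\le\tau_0$, apply Lemma~\ref{compare} with $u=0$ and $\ell=\tin^2$ on $|x|\le\eps_8(\tau)/2$. For small $\beta$ it gives $\|h\|\le e^{-3\kappa\tin/4}$ on half of this interval. By Lemma~\ref{trick}(b), at time $\tau_0$ the tensor $h$ is holomorphic and bounded by $e^{-\kappa\tin/2}$ on the disc about $x(\tau_0)$ of radius $\theta\eps(\tin)\ge2\eps_7(\tau_0)$.

Suppose inductively that, at $\tau_k$, $h$ is good and $|P|\le\delta_2e^{-\tau_{k+1}}$ on the disc about $x(\tau_k)$ of radius $2\eps_7(\tau_k)$. Apply Corollary~\ref{disc}. On the disc of radius $c_1\eps_7(\tau_k)$ we have $|p|\le2\delta_2$. On its real diameter, \eqref{deg} and \eqref{Rp} give $|p|\le Ce^{-\beta\tau}$. By the two constants theorem, $|p|\le Ce^{-\beta\tau/2}$ on a fixed fraction of the disc. By \eqref{drift} this smaller disc contains the one required at $\tau_{k+1}$. This completes the induction, and $|x(\tau)-x_\infty|\le\eps(\tau)$.

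It remains to estimate $n$. By \eqref{change}, $n(x_\infty,\tau)$ has a limit $n_\infty=O(e^{-\beta\tin})$, and \eqref{conv} holds for $\tau\le3\tau_0$. For larger $\tau$, choose $\tau_k\in[\tau/3,\tau/2]$. After $\tau_k$ the function $n$ changes by $O(e^{-\beta\tau/3})$. At $\tau_k$ its oscillation over $|x-x_\infty|\le\eps_6(\tau)$ is $O(\eps_6(\tau)/\eps_7(\tau_k))$, by Cauchy's estimate.
\end{proof}

This proof uses the chart only over $|x-x(\tau)|\le\eps_8(\tau)$. Translate so that $x_\infty=0$, and write $P_k=P(\cdot,\tau_k)$. Let $\rho_0=\eps_7(\tau_0)$. Let $\rho_{k+1}$ be the largest radius not exceeding $c_1\rho_k/2$ on which $|P_{k+1}|\le\delta_2e^{-\tau_{k+2}}$. By Corollary~\ref{disc} and Proposition~\ref{persist}, $h$ is good on $|x|<\rho_k$ at $\tau_k$, and $\rho_k\ge\eps_7(\tau_k)$.

\begin{prop}\label{order}
One of the following holds.

(a) There are an integer $m\ge3$ and a real $\alpha\ne0$ such that $|\alpha|\rho_k^m\sim\delta_2e^{-\tau_{k+1}}$ and
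\[
P_k(x)=(1+o(1))\,\alpha x^m\qquad\text{for complex }x\text{ with }\rho_{k+8}\le|x|\le\rho_{k+2}.
\]

(b) A neighborhood of $z$ consists of pinch points, and $|t|R\le2$ on it at late times.
\end{prop}

\begin{proof}
Put $d_k=\log(\rho_k/\rho_{k+1})$ and $M_k(r)=\sup_{|x|<r}|P_k|$. Suppose first that $\rho_{k+1}<c_1\rho_k/2$ for some $k$. Then $M_{k+1}(\rho_{k+1})=\delta_2e^{-\tau_{k+2}}$. Since $q^{10}<1+\beta/2$, \eqref{change} gives
\[
M_k(\rho_k)\le\delta_2e^{-\tau_{k+1}},\quad M_k(\rho_{k+1})\ge\tfrac12\delta_2e^{-\tau_{k+2}},\quad M_k(\rho_{k+2})\le2\delta_2e^{-\tau_{k+3}}.
\]
By the three circles theorem,
\begin{equation}\label{hadamard}
d_{k+1}\ge\frac{\tau_{k+3}-\tau_{k+2}-C}{\tau_{k+2}-\tau_{k+1}+C}\,d_k\ge\Bigl(q-\frac{C_\beta}{\tau_k}\Bigr)d_k\ge\sqrt q\,d_k.
\end{equation}
So the assumed inequality, and with it \eqref{hadamard}, holds for all later $k$. The ratios $d_k/\tau_k$ are bounded, and they increase up to summable relative errors. They therefore have a positive limit. Hence $\log\rho_k\sim-\tau_{k+1}/m$ for a real number $m$, and $m>2$ because $\rho_k\ge\eps_7(\tau_k)$.

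For $1\le i\le9$ we have $M_k(\rho_{k+i})\sim\delta_2e^{-\tau_{k+i+1}}$. By convexity,
\[
M_k(r)=r^me^{o(\tau_k)}\qquad\text{for }\rho_{k+9}\le r\le\rho_{k+1}.
\]
Apply Cauchy's estimate at $\rho_{k+1}$ to the Taylor terms of degree $l>m$, and at $\rho_{k+9}$ to those of degree $l<m$. On the annulus in (a), the term of degree $l\ne m$ is then at most $e^{-c|l-m|\tau_k}M_k(|x|)$. So $m$ is an integer, and the term $\alpha_kx^m$ dominates the sum of the others. In particular $|\alpha_k|=e^{o(\tau_k)}$. By \eqref{change},
\[
|\alpha_{k+1}-\alpha_k|\le Ce^{-(1+\beta)\tau_k}\rho_{k+1}^{-m}\le e^{-\beta\tau_k/2}.
\]
Thus $\alpha_k$ has a nonzero limit, and (a) holds.

Now suppose $\rho_k=(c_1/2)^k\rho_0$ for all $k$.

\textbf{Claim:} There are $c,C>0$ such that the following holds for large $k$. Suppose that, at $\tau_k$, $h$ is good with $|P|\le\delta_2e^{-\tau_{k+1}}$ on $V_\rho$, where $\rho_k/2\le\rho\le1$. Then the corresponding statement holds at $\tau_{k+1}$ on $V_{(1-Cq^{-ck})\rho}$.

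Start the model equation on $V_\rho$ at time $\tau_k$, and put $r_k=1$. For $k<i\le2k$, use Lemma~\ref{model} to continue $u$ on $|\zeta|<r_{i-1}$ until $\tau_i$. Let $r_i\le r_{i-1}$ be the largest radius on which the function $P$ of the model is at most $\frac12\delta_2e^{-\tau_{i+1}}$ in modulus at time $\tau_i$.

We show inductively that $r_i\ge\rho_{i+1}$. Since $\rho_{2k+1}\ge1/N$ for large $k$, this also justifies the construction. As $\tau_{2k}\le\tau_k^2$, Lemma~\ref{shadow} shows that $h$ and the model differ by at most $\exp(-N^{1/4})$ on $|x|<c_1\rho r_{i-1}$. The true function $P_i$ is at most $2\delta_2e^{-\tau_{i+2}}$ on $|x|\le\rho_{i+1}$. Hence $r_i\ge\min(c_1r_{i-1},\rho_{i+1})=\rho_{i+1}$.

If $r_{k+1}<1$, the proof of \eqref{hadamard} applies to the radii $r_i$. In either case
\[
q^{(k-1)/2}\log(1/r_{k+1})\le\log(1/r_{2k})\le Ck.
\]
Apply Lemma~\ref{shadow} with $r=r_{k+1}$. The H\"older continuity of $\varphi$ and the margins in Lemma~\ref{model} give the claim.

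Iterate the claim from $\rho=\rho_k$ with $k$ large. The product of the factors exceeds $1/2$. So $h$ is holomorphic and small on one fixed domain at all late times, and \eqref{Rp} holds near $x=0$. By \eqref{drift}, all points near $z$ remain in this region. This proves (b).
\end{proof}

We fix these choices for each pinch point. Its \emph{order} is $m$ in case (a), $\infty$ in case (b), and $2$ if it is nondegenerate.

\section{Finite Order $\Longrightarrow$ Blow-up Rates}\label{rates}

Let $z$ have finite order $m$, and follow a nearby point $z'$ in the charts of $z$.

If $m=2$, fix a large $Y$. We say that $z'$ \emph{departs} at the first step $j$ at which its coordinate satisfies $|y|\ge Y$, and we put $\sigma(z')=r_j$. If $m\ge3$, it departs when first $|x|=\eps_6(\tau)$. We then let $\xi$ be its coordinate at that time and put $\sigma(z')=|\xi|$.

Put $\sigma=0$ at points that never depart, such as $z$. At these points $\sigma$ is continuous. Among points that have not yet departed, $|t|R\to1$ and $\lambda\to0$ uniformly as $t\to0$. Below, $n_0$ denotes the first component of $n_\infty$.

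\begin{prop}\label{track}
For each small $\gamma>0$ there is $\delta>0$ with the following property. Let $0<\sigma=\sigma(z')<\delta$, and let $(z',t)$ be $\delta$-cylindrical. Then $R(z',t)\le\sigma^{-2m}$. If $m=2$, then $|t|R(z',t)\le C$. If $m\ge3$, one of the following holds.

(i) $|t|\ge c\sigma^m$, and $|t|R\le2$ and $\lambda\le C|t|^\beta$ at $(z',t)$.

(ii) The time $t$ lies in a step that starts from a sloped neck at $(z',t_j)$. Up to factors in $[1-\gamma,1+\gamma]$,
\[
t_j+r_j^2=\alpha\xi^m,\qquad|a_j|r_j=|\nabla R^{-1}|(z',t_j)=\frac{m|\alpha|\sigma^{m-1}}{\sqrt{1+n_0}}.
\]
\end{prop}

\begin{proof}
Fix $\Lambda$, and then a small $\bar E$. By Lemma~\ref{backward} there is a time $-\delta'$ such that the iteration along $z'$ runs until $t$ with $E_j\le\bar E$, when started from any sufficiently good neck at or after $-\delta'$. Below, $o(1)$ refers to $\sigma\to0$.

\emph{Case $m=2$.} We may assume that $z'$ has departed by time $t$. At departure $Y\le|y|\le2\Lambda^{1/2}Y$. Recentering the neck of $z$ shows that $z'$ is a sloped neck with $a=(2+o(1))b_jy$ and squared scale $r_j^2(1+b_jy^2+o(b_j))$. For $z$ itself, \eqref{clock} gives $t_j+r_j^2=O_\Lambda(b_jr_j^2)$. By Lemma~\ref{sloped}, each later neck at $z'$, of scale $r'$ at time $t'$, satisfies
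\[
t'+r'^2=b_jr_j^2\bigl(y^2+O_\Lambda(|y|)\bigr)>0
\]
if $Y$ is large. Hence $|t|R\le C$. The same lemma gives $r'\ge cb_jr_j=\sigma^{1+o(1)}$, which proves $R\le\sigma^{-4}$.

\emph{Case $m\ge3$.} We take $\Lambda^{1/2m}\ge4C_0$. Choose $k$ with $\rho_{k+4}<\sigma\le\rho_{k+3}$, and define $\tau'$ by $M_k(4\sigma/c_1)=\delta_2e^{-\tau'}$. Then $e^{-\tau'}$ is comparable to $\sigma^m$, and Corollary~\ref{disc} continues $h$ on $|x|<4\sigma$ from $\tau_k$ until $\tau'$. By \eqref{drift}, $z'$ has coordinate $(1+o(1))\xi$ from its departure until $\tau'$. So (i) holds until $\tau'$, by \eqref{Rp}. Assume that $t$ is later.

On any interval $[\tau'-H,\tau']$ with $H$ fixed, \eqref{change} and \eqref{Rp} give
\[
R^{-1}=|t|+\alpha x^m+o(\sigma^m)\qquad\text{for complex }x\text{ with }\sigma/2\le|x|\le2\sigma.
\]
By Cauchy's estimate, at bounded rescaled distance from $z'$,
\begin{equation}\label{slope}
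\partial_xR^{-1}=(1+o(1))\,m\alpha\xi^{m-1}.
\end{equation}

Run the iteration along $z'$ from $-\delta'$, and consider its steps in this interval. Their scales are comparable to $\sigma^{m/2}$. So \eqref{slope} and \eqref{curv} give $E_j\ge cr_j^{1-2/m}$. If $e_j>c_0\mu_j$, then by \eqref{cone} the same held at all earlier steps, and
\[
E_j\le C(2C_0\Lambda^{-1/2})^j\le Cr_j^{1-1/m}.
\]
This is impossible for small $\sigma$. Thus $e_j\le c_0\mu_j$ at these steps, and $E_j=o(1)$ by \eqref{mu} and (i). Since $H$ is arbitrary, \eqref{cone} gives $e_j=o(\mu_j)$ at the last step before $\tau'$.

At that step both axial directions approach the kernel of $\Ric$, so $r_j\partial_x=\pm\sqrt{1+n_0}\,\partial_y+o(1)$. Comparing \eqref{slope} with \eqref{curv} gives $b_j=o(a_j)$. The neck is therefore sloped, and the formulas in (ii) hold there up to factors $1+o(1)$. Lemma~\ref{sloped} carries them to all later steps if $\bar E$ is small. Finally $R\le C(|a_j|r_j)^{-2}\le\sigma^{-2m}$.
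\end{proof}

Cover $Z$ by finitely many neighborhoods $U$ of pinch points. We take each $U$ either as in Proposition~\ref{order}(b), or so small that Proposition~\ref{track} applies on it for one fixed $\gamma$. In the second case
\begin{equation}\label{zero}
\sigma=0\quad\text{on }Z\cap U.
\end{equation}

\medskip\noindent\textbf{Proof of Theorem~\ref{rate}:}
\begin{proof}
Call the center $z$ of one of these neighborhoods \emph{fast} if $3\le m<\infty$ and either $m$ is odd or $\alpha<0$. For such $z$ put
\[
\Gamma_z(t)=(1+n_0)\,m^{-2}|\alpha|^{-2/m}\,|t|^{-2+2/m}.
\]

\emph{Upper bound.} Let $(z_i,t_i)$ be $\delta_i$-cylindrical, with $\delta_i\to0$ and $|t_i|R\to\infty$. By Lemma~\ref{backward} and \eqref{zero}, a subsequence lies in one $U$, whose center $z$ has finite order, and $\sigma(z_i)\to0$. Only alternative (ii) of Proposition~\ref{track} is possible. In it $r_j^2=o(|t_i|)$, so $t_i=(1+o(1))\alpha\xi^m$. Thus $z$ is fast. Moreover, at a time earlier than $t_i$ by $O(1/R)$,
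\begin{equation}\label{gam}
|\nabla R^{-1}|^{-2}(z_i)=(1+o(1))\,\Gamma_z(t_i).
\end{equation}

Now suppose $|t_i|\max R(\cdot,t_i)\to\infty$, and blow up at maximum points. If the limit is the cylinder or its quotient, then $|\nabla R|^2=o(R^3)$, and \eqref{gam} gives $\max R=o(\Gamma_z(t_i))$. If it is the Bryant soliton, apply \eqref{gam} to points that recede slowly from the tip. By \eqref{bryant}, $\max R=(1+o(1))\Gamma_z(t_i)$.

So if there is no fast center, the flow is of Type I. No blow-up limit is then steady. The limit at maximum points is cylindrical and cannot become singular before the rescaled singular time, so $\limsup|t|\max R\le1$. A pinch point gives the reverse inequality. If there are fast centers, we have shown $\max R\le(1+o(1))\max_z\Gamma_z$.

\emph{Lower bound.} Let $z$ be fast. Fix $\gamma$, and a small $\delta$ as in Proposition~\ref{track}. At a very late time $\tau$, draw an axial segment of length $10\eps(\tau)$ from $z$ toward the side where $\alpha x^m<0$. By \eqref{drift}, $\sigma\le12\eps(\tau)$ on the segment, and its endpoint has $\alpha\xi^m<0$. By Proposition~\ref{track}, the endpoint is not $\delta$-cylindrical for $t$ near $0$. Since $|\partial_tR^{-1}|\le C$, we have $R\ge1/\delta$ on the segment at all later times. Hence for every $t$ near $0$ the segment contains a point with $\lambda=\delta$.

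This point satisfies (ii), and $|a_j|\ge c(\delta)$ by \eqref{during}. Thus $r_j^2\le C_\delta\sigma^{2m-2}\le\gamma\sigma^m$, and $t=(1+O(\gamma))\alpha\xi^m$. As $t\to0$, the blow-up limits at these points are Bryant solitons. By (ii) and \eqref{bryant}, the curvature at the tip is $\Gamma_z(t)$ times a factor that tends to $1$ as $\gamma,\delta\to0$.

Therefore $\max R\sim\max_z\Gamma_z$. The maximum is over finitely many $z$, so the theorem follows.
\end{proof}

\section{Polynomial Curvature Bounds $\Longrightarrow$ Genericity}\label{gen}

We first prove three lemmas. In the variable $y=(x-x_\infty)/\eps$, the linear part of \eqref{pde} is $\mathcal L=\partial_y^2-\frac y2\partial_y+L$. It is self-adjoint for the $L^2$ norm $|\cdot|_2$ with weight $e^{-y^2/4}$. Its eigenvalues are those in \eqref{spec} minus nonnegative multiples of $1/2$.

\begin{lem}\label{gap}
Let $\nu$ be real and not an eigenvalue. Put $\mathcal Q(d)=|d_+|_2^2-|d_-|_2^2$, where $d_\pm$ are the spectral components above and below $\nu$. Let $d$ have compact support in $y$ and solve $\partial_\tau d=\mathcal Ld+\mathcal Ed+f$. Suppose that $\mathcal E$ has order two, with coefficients small depending on $\nu$, and leading coefficients small in $C^1$. Then
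\[
\frac d{d\tau}\mathcal Q(d)\ge2\nu\mathcal Q(d)-C_\nu|f|_2^2.
\]
\end{lem}

\begin{proof}
We have $\langle(\mathcal L-\nu)d,d_+-d_-\rangle\ge c_\nu|d|_{H^1}^2$. Integration by parts and the Gaussian inequality $|yd|_2\le C|d|_{H^1}$ show that $|\langle\mathcal Ed,d_+-d_-\rangle|$ is at most half of the right side. The other half absorbs $f$.
\end{proof}

\begin{lem}\label{twisted}
Let $z$ be degenerate and let $Y_0$ be given. Then either $\Phi$ in \eqref{deg} is injective over $|y|\le Y_0$ for arbitrarily large integers $\tau$, or, after decreasing $\kappa$, we can arrange $\Phi\circ\iota=\Phi$ in \eqref{deg} for all $|t|\le\kappa$.
\end{lem}

\begin{proof}
If some blow-up limit at $z$ is the cylinder, the first case holds. Otherwise all limits are the quotient, and $z$ stays at bounded rescaled distance from its central projective plane. In a limit flow the distance to this plane is constant while the scale shrinks to zero. So the rescaled distance tends to zero. Start the iteration from an invariant immersion and omit the translations. All the other operations preserve the symmetry, and $z$ stays over $|y|\le1$. By \eqref{curv} and \eqref{deg}, the degenerate alternative occurs again.
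\end{proof}

We call $z$ \emph{plain} in the first case and \emph{twisted} in the second. By Theorem~\ref{rate}, we may decrease $\kappa$ so that also
\begin{equation}\label{poly}
|\Rm|\le\kappa^{-1}|t|^{-2}
\end{equation}
everywhere, and so that $\kappa$ controls the bounds in Theorem~\ref{canon}. We choose $\beta$ so that Proposition~\ref{persist} holds for both $\beta$ and $2\beta$.

\begin{lem}\label{lipschitz}
There is $K=K(\kappa)$ with the following property. Consider flows on $M$ with singular time $0$, each satisfying \eqref{poly} and with a marked point satisfying \eqref{deg}. Let $G$ denote the metric at time $\tin$. Suppose that one immersion $\Phi$ satisfies the hypothesis of Proposition~\ref{persist} for all of them. Let $\tau_*\in\tin+\mathbb N$ be large. Suppose that the metrics $G$, in $C^{20}$, and the lifted marked points lie within $e^{-K\tau_*}$ of those of one member.

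Then $\Phi$ can be continued to charts for all members so that \eqref{conv} holds and, for any two members,
\[
|h-h'|_{C^2}\le e^{K\tau}|G-G'|_{C^{20}}\qquad\text{over }|x-x_\infty|\le\eps_6(\tau),\quad\tin\le\tau\le\tau_*.
\]
If $\Phi\circ\iota=\Phi$ and the marked points are twisted, then the charts are invariant and all $x_\infty$ vanish.
\end{lem}

\begin{proof}
Let $g(t)$ be the distinguished member. The Anderson-Chow inequality \cite{AC} states that $R\,\Rm(k,k)\le|\Ric|^2|k|^2$ for symmetric two-tensors in dimension three. By the maximum principle and Theorem~\ref{canon}, it follows that $\sup|k|/(R+C)$ grows by at most a bounded factor along solutions of the Lichnerowicz heat equation. By \eqref{poly}, the solution operator from time $s$ to time $t$ thus has norm at most $C|t|^{-2}$ on $C^0$.

Evolve each $G$ by the Ricci-DeTurck flow $\tilde g$ with background $g(t)$. By \eqref{poly}, local Schauder estimates hold at the length scale $c|t|$. As long as $\tilde g-g$ and $\tilde g'-g$ are at most $e^{-10\tau_*}$ in the scaled norms, the difference $k=\tilde g-\tilde g'$ solves the linear equation with forcing at most $Ce^{-10\tau_*}|t|^{-2}$ times its scaled $C^2$ norm. Duhamel's formula and the Schauder estimates absorb this term. We obtain
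\[
|\tilde g-\tilde g'|_{C^{15}}\le e^{C\tau}|G-G'|_{C^{20}}.
\]
Taking $\tilde g'=g$ shows that the smallness assumption persists until $\tau_*$ if $K$ is large.

Let $\Phi_t$ be the chart of $g$ given by Proposition~\ref{persist} with parameter $2\beta$. It is defined over an interval of radius $\eps_{12}(\tau)$. Let $\chi$ be a cutoff supported there and equal to $1$ up to radius $\eps_{11}(\tau)$. For each member put
\[
\hat g=\bar g+\chi(\Phi_t^*\tilde g-\bar g),\qquad V=\chi\,\Phi_t^*W(\tilde g,g)+W\bigl(\bar g+\chi(\Phi_t^*g-\bar g),\bar g\bigr).
\]
On the whole cylinder solve $\partial_tF=\Delta_{\hat g,\bar g}F+dF(V)$ starting at the identity, where $\Delta_{\hat g,\bar g}$ is the harmonic map Laplacian. For the distinguished member $F$ is the identity. By the Schauder estimates on unit intervals of $\tau$, the other solutions exist until $\tau_*$. They depend on $G$, in $C^5$, with Lipschitz constant $e^{C\tau}$.

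Where $\chi=1$, the metric $F_*\hat g$ is the member's flow written in a chart, and the asserted estimate follows. The marked points are carried by vector fields that differ by at most $e^{C\tau-K\tau_*}$. By Gronwall's inequality they stay within $\eps(\tau)$ of each other until $\tau_*$. So these charts cover the region used in the proof of Proposition~\ref{persist}. Continue them after $\tau_*$ by Lemma~\ref{extend}. That proof then gives \eqref{conv}.

In the twisted case use even cutoffs. If $x_\infty\ne0$, then at the time when $|x_\infty|=10\eps(\tau)$ the marked point would be too far from the central plane to satisfy the invariant form of \eqref{deg}.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem~\ref{generic}:}
\begin{proof}
A Type II flow has a fast, hence degenerate, pinch point. So it suffices to show that the metrics with a degenerate pinch point form a meagre set.

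Consider triples $(g,T,z)$ consisting of an initial metric, its singular time, and a degenerate point. Fix a large constant $Y_0$. Sort the triples into countably many classes according to the following data: a value $\kappa\in1/\mathbb N$ as above; whether $z$ is plain or twisted; and an integer $\tin$, large depending on $\kappa$, at which Lemma~\ref{twisted} applies. By second countability, it suffices to show that each triple $(g_0,T_0,z_0)$ has a neighborhood $\mathcal U$ in its class whose metrics form a nowhere dense set.

\emph{Step 1: the perturbation.} Let $\Phi$ be the immersion for $z_0$ at $\tin$. Cut off the tensor $yg_S$, or $y^2g_S$ in the twisted case, between $|y|=Y_0/2$ and $Y_0$. By Lemma~\ref{twisted} it defines a tensor $k_*$ on $M$.

For $(g,T)$ near $(g_0,T_0)$, let $G(g,T)$ be the Ricci-DeTurck flow of $g$ after time $T-e^{-\tin}$, with the Ricci flow of $g_0$ as background. This is a $C^1$ map from $C^{2,1/2}\times\R$ to $C^{20}$. At $(g_0,T_0)$ its derivative in $T$ is $-2\Ric$. Its derivative in $g$ is the solution operator of the Lichnerowicz heat equation.

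This operator has dense range in $C^\infty$. Indeed, a distribution annihilating the range gives a solution of the adjoint equation that vanishes at the initial time, and this solution is zero by backward uniqueness. Choose a smooth $k$ whose image is very close to $k_*$.

Suppose that the metrics in $\mathcal U$ are dense near some $g_*$. Take $\tau_*$ very large, and put
\[
\hat\tau=10K\tau_*/\beta,\qquad\Delta=e^{-(1/2-\beta)\hat\tau}.
\]
For each $s\in\Delta\mathbb Z$ in a fixed small interval, choose a triple in $\mathcal U$ whose metric is within $\Delta^2$ of $g_*+sk$ in $C^{20}$. Translate its singular time to $0$. Apply the diffeomorphism, close to the identity, that makes its metric at $\tin$ equal to $G(g,T)$. If $\mathcal U$ is small, $\Phi$ satisfies the hypothesis of Proposition~\ref{persist} for all these flows.

For two of them put $\mathsf D=|s-s'|+e^{\tin}|T-T'|\ge\Delta$. Then $|G-G'|_{C^{20}}\le e^{C\tin}\mathsf D$ with $C=C(\kappa)$. At time $\tin$,
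\begin{equation}\label{initial}
h-h'=(s-s')\,y^lg_S-e^{\tin}(T-T')\,g_S+\text{error},
\end{equation}
where $l=1$ in the plain case and $l=2$ in the twisted case. The Gaussian norm of the error is an arbitrarily small multiple of $\mathsf D$, if $Y_0$ and $\tin$ are large and $\mathcal U$ is small.

\emph{Step 2: two flows with nearby pinch points.} Divide the five-dimensional range of $(s,T,z)$ into $O(e^{10K\tau_*})$ cells of diameter $e^{-2K\tau_*}$. One cell contains at least $c\Delta^{-1}e^{-\beta\hat\tau}$ of the triples. Give these flows the charts of Lemma~\ref{lipschitz}. Their positions $x_\infty$ lie in $[-1,1]$, so two of them satisfy
\[
|x_\infty-x_\infty'|\le C\Delta e^{\beta\hat\tau}=C\eps_2(\hat\tau).
\]
Both charts then satisfy \eqref{conv} over $|x-x_\infty|\le\eps_1(\tau)$, that is $|y|\le e^{\beta\tau}$, until time $\hat\tau$.

Cut off $h-h'$ between $|y|=e^{\beta\tau}/2$ and $e^{\beta\tau}$. The result $d$ satisfies the hypotheses of Lemma~\ref{gap}, with
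\[
|f|_2\le\exp(-e^{\beta\tau})\,|h-h'|_{C^1}\le e^{-\tau}\mathsf D.
\]
The last inequality follows from Lemma~\ref{lipschitz} for $\tau\le\tau_*$. For later times it follows from \eqref{conv} and $\mathsf D\ge\Delta$.

\emph{Step 3: plain points.} Take $\nu=1/2-\beta/8$. The eigenfunctions above $\nu$ span $g_S$ and $yg_S$. So \eqref{initial} gives $\mathcal Q(d)\ge c\mathsf D^2$ at $\tin$, with $c$ independent of $\tin$. The bounded translation of $y$ does not affect this. By Lemma~\ref{gap}, at time $\hat\tau$,
\[
\mathcal Q(d)\ge\tfrac c2\Delta^2e^{2\nu(\hat\tau-\tin)}\ge\tfrac c2e^{\beta\hat\tau-\tin}.
\]
For large $\tau_*$ this contradicts the boundedness of $h$ and $h'$.

\emph{Step 4: twisted points.} Now $x_\infty=x_\infty'=0$, so Step 2 applies for all $\tau$. Put $v=h-\Sigma(0,n_\infty)$ and $v'=h'-\Sigma(0,n_\infty')$. Let $d$ be the cutoff of $v-v'$, and put $\mathsf D'=\mathsf D+|n_\infty-n_\infty'|$. By \eqref{family},
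\[
\mathcal F(\Sigma(0,n_\infty)+v')-\mathcal F(\Sigma(0,n'_\infty)+v')=O\bigl(|n_\infty-n_\infty'|\,\|v'\|\bigr).
\]
So Lemma~\ref{gap} applies with $|f|_2\le C\mathsf D'e^{-\beta\tau/4}$.

Take $\nu=-\beta/8$. The span of the eigenfunctions above $\nu$ contains $g_S$, $y^2g_S$ and $\ker L$. Hence \eqref{initial} gives $\mathcal Q(d)\ge c\mathsf D'^2$ at $\tin$. It follows that
\[
\mathcal Q(d)\ge\tfrac c2\mathsf D'^2e^{-\beta(\tau-\tin)/4}
\]
for all $\tau\ge\tin$. But $\mathcal Q(d)\le Ce^{-\beta\tau/2}$ by \eqref{conv}, a contradiction.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
Every integer $m\ge3$ occurs in Theorem~\ref{rate} on $S^3$, by \cite{AIK}. So the exceptional set in Theorem~\ref{generic} can be nonempty, and no exponent smaller than $2$ bounds the curvature of all flows. The round $S^3$ gives the limit $3/2$. The standard product $S^1\times S^2$ gives the limit $1$, and it shows that Proposition~\ref{order}(b) occurs.
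\end{example}

\begin{example}
Compactness is necessary in Theorem~\ref{rate}. Wu \cite{Wu} constructed complete flows on $\R^3$ with blow-up rate $(T-t)^{-p}$ for each real $p\ge2$.
\end{example}

\section{Applications}\label{app}

\noindent\textbf{Proof of Theorem~\ref{limit}:}
\begin{proof}
Lebesgue spaces and measures refer to the initial metric unless stated otherwise. Put $\Omega=M\setminus S$.

\emph{Step 1: the pinch set is small.} Consider a neighborhood $U$ from Section~\ref{rates} whose center has finite order. Points with $\sigma\le s$ have not departed at time $-s$. So they have $g(-s)$-volume at most $Cs^{3/2-6\beta}$. At late times before departure $R\le9/(8|t|)$. Since $\partial_t\,d\mathrm{vol}=-R\,d\mathrm{vol}$,
\begin{equation}\label{vol}
\operatorname{Vol}\{z'\in U:\sigma(z')\le s\}\le Cs^{1/4}.
\end{equation}
By \eqref{zero}, $Z\cap U$ is a null set. The other neighborhoods lie in $Z$. So the interior of $Z$ is closed, and it is empty because $S\ne M$. Thus all centers have finite order and $Z$ is a null set.

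\emph{Step 2: distance control.} Let $\Theta(z)$ be the exponential of the time integral of the negative part of the least Ricci eigenvalue at $z$. Then $g(t)$ is at most $\Theta^2$ times the initial metric. Given $\gamma>0$, take $\delta$ small. At late times that are not $\delta$-cylindrical, either $\Ric>0$ or the curvature is bounded. Let $R_*(z)$ be the supremum of $R$ over the $\delta$-cylindrical times of $z$, or $1$ if there are none. By Lemma~\ref{backward}, $\partial_tR^{-1}\le-1/2$ from $-\delta$ until the last such time. Since $\Ric\ge-\gamma R-C_\gamma$,
\[
\Theta\le C_\gamma R_*^{2\gamma}.
\]
For small $\delta$ we have $R_*=1$ outside the sets $U$, and $R_*\le\sigma^{-2m}$ inside them. So \eqref{vol} gives $\Theta\in L^p$ for every finite $p$. The gradient of a $g(t)$-distance function is at most $\Theta$. By Morrey's inequality the distances $d_t$ are uniformly H\"older continuous on $M\times M$.

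\emph{Step 3: the GH limit.} Let $d_\infty$ be any uniform subsequential limit of $d_t$. Its metric quotient $X'$ is a compact length space. By smooth convergence, $\Omega$ embeds in $X'$ as an open set, locally isometrically, and disjointly from the image of $S$.

At a point of $S\setminus Z$ we have $R\ge c/|t|$, and $\lambda\ge c>0$ at late times by Lemma~\ref{backward}. So $g(t)\to0$ there. By dominated convergence, each function $d_\infty(z,\cdot)$ has zero gradient almost everywhere on $S$. If a ball of radius $r$ about $z$ in $X'$ missed $\Omega$, then $(r-d_\infty(z,\cdot))_+$ would be constant on $M$, which is impossible. So $\Omega$ is dense in $X'$.

A point of $X'\setminus\Omega$ is therefore a limit of points of $\Omega$ at which the curvature of $g_T$ tends to infinity. By Theorem~\ref{canon} and \eqref{bryant}, at suitable late times these lie at distance $o(1)$ from $o(1)$-cylindrical points. Lemma~\ref{backward} shows that $X'\setminus\Omega$ is the image of $Z$. This image is finite, because points with $\sigma=0$ have $d_\infty$-distance zero from the center of $U$.

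The fibers of $M\to X'$ are connected. Indeed, two points in a fiber are joined by $g(t)$-geodesics of vanishing length, and a Hausdorff limit of these is a connected subset of the fiber. So the fibers over $X'\setminus\Omega$ are exactly the components of $S$, and there are finitely many. A length metric is determined by the topology and its local form off a finite set. Hence $X'=X$, and $d_t\to d_\infty$ uniformly without passing to a subsequence.

\emph{Step 4: the SWIF limit.} Embed $(M,d_t)$ and $X$ isometrically in $\ell^\infty(M)$ by their distance functions. Let $\Omega'\subset\Omega$ be a compact smooth domain. The linear homotopy between its two images bounds their flat distance by $C(\Omega')\sup|d_t-d_\infty|$, which tends to zero. The volume forms of $g(t)$ are uniformly bounded and tend to zero on $S$. So the mass of the remaining parts tends to $2\operatorname{Vol}_{g_T}(\Omega\setminus\Omega')$. Exhausting $\Omega$ completes the proof.
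\end{proof}

\end{document}
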